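\documentclass[11pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\X}{\mathcal X}
\newcommand{\fS}{\mathfrak S}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{On the Latin squares and hypercubes with the most transversals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $T(d,n)$ be the largest number of transversals of a $d$-dimensional Latin hypercube of order $n$. Taranenko, Glebov and Luria determined $T(2,n)$ up to a factor of $e^{o(n)}$.

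We prove an exact structural result. For fixed $d\ge2$ and large $n$, every hypercube with $T(d,n)$ transversals is the table of an abelian group, unless $d$ is even and $n\equiv2\pmod 4$. In that case it arises from such a table by turning subcubes of order $2$. We also prove a stability theorem and find $T(d,n)$ up to a factor of $1+o(1)$ in every dimension.
\end{abstract}

\maketitle

\section{Introduction}

Fix $d\ge2$ and put $r=d+1$. Let $V$ be the disjoint union of $r$ \emph{classes} $V_1,\dots,V_r$ of $n$ \emph{points} each. A \emph{tuple} is a set with one point in each class. A \emph{$d$-dimensional Latin hypercube of order $n$} is a set $L$ of tuples, called \emph{entries}, such that any $d$ points from different classes lie in exactly one entry. A \emph{transversal} is a partition of $V$ into entries. For $d=2$ the classes are the rows, columns and symbols of a Latin square. Let $T(L)$ be the number of transversals of $L$, let $T(d,n)$ be its maximum, and write $T(n)=T(2,n)$.

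McKay, McLeod and Wanless~\cite{MMW} computed $T(n)$ for $n\le9$ and gave general bounds. Their best examples of orders $10$ to $21$ are tables of abelian groups when $n\not\equiv2\pmod4$. When $n\equiv2\pmod 4$ they are \emph{turn-squares}, obtained from a group table by switching the two symbols in some of its $2\times2$ subsquares. Such squares go back to Parker; see the survey~\cite{Wa}. The order of $\log T(n)$ was settled by Taranenko, who proved the upper bound below, and by Glebov and Luria, who gave an entropy proof of it and a matching construction.

\begin{theorem}[\cite{Ta,GL}]\label{old}
We have $T(d,n)\le\left((1+o(1))n^{d-1}/e^d\right)^n$. Equality holds for $d=2$, and along an infinite sequence of orders for every $d\ge3$.
\end{theorem}

Much more is known about particular hypercubes. Put
\[
M=\fS\,\frac{n!^d}{n^{n-1}},\qquad\text{where $\fS=e^{-1/2}$ if $d=2$ and $\fS=1$ if $d\ge3$.}
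\]
Eberhard, Manners and Mrazovi\'c~\cite{EMM1} proved that a cyclic square of odd order has $(1+o(1))M$ transversals. Eberhard~\cite{Eb} extended this to all dimensions and all abelian groups without a parity obstruction. Nonabelian groups are treated in~\cite{EMM2}, and random and quasirandom squares in~\cite{Kw,EMM3}. Theorem~\ref{old} leaves room for other hypercubes to beat the groups by a factor of $e^{o(n)}$.

We show that they do not beat them at all, apart from one congruence class. Let $k=2$ if $d$ is even and $n\equiv2\pmod4$, and let $k=1$ otherwise. Call $L$ \emph{standard} if its points can be labelled by an abelian group $G$ of order $n/k$, with each label used $k$ times in each class, so that the labels in every entry sum to zero. For $k=1$ this says that $L$ is the table $\{x_1+\dots+x_r=0\}$ of an abelian group, up to renaming points. For $k=2$ it says that $L$ is obtained from the table of $\Z_2\times G$ by choosing freely between the two fillings of each of its $(n/2)^d$ subcubes of order $2$ indexed by $G$.

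\begin{theorem}\label{main}
For every $d\ge2$ and all sufficiently large $n$, every Latin hypercube with $T(d,n)$ transversals is standard. Moreover, $T(d,n)=(1+o(1))M/k$.
\end{theorem}

The first assertion is the case $\varepsilon=0$ of a stability theorem.

\begin{theorem}\label{stab}
For every $d\ge2$ there are $n_0$ and $\varepsilon_0>0$ with the following property. If $n\ge n_0$, $0\le\varepsilon\le\varepsilon_0$ and $T(L)\ge(1-\varepsilon)T(d,n)$, then $|L\setminus L'|\le2^{d+1}\varepsilon n^{d-1}$ for some standard hypercube $L'$.
\end{theorem}

The scale $n^{d-1}$ is the natural one, since each entry of a group table lies in a proportion $n^{1-d}$ of its transversals. Together with~\cite{EMM2}, Theorem~\ref{main} has the following consequences for squares.

\begin{corollary}\label{cor}
Let $n$ be large. If $n$ is odd and squarefree, then $T(n)$ is attained only by the table of $\Z_n$. If $n=2^a$, it is attained only by the table of $\Z_2^a$. If $n=2^ab$ with $b$ odd and $a\ne1$, then
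\[
T(n)=e^{-1/2}\left(1+\frac1{3n}+\frac{2^a}{4n^2}+O(n^{-2})\right)\frac{n!^2}{n^{n-1}}.
\]
\end{corollary}

Our main tool is a formula for $T(L)$, valid for every $L$, as a sum over ``approximate characters''. Its model is the circle method of~\cite{EMM1,EMM2,EMM3}, from which we take the division into major and minor arcs and a spanning tree count. Those papers control the minor arcs by group structure or by quasirandomness. We use instead an inequality of Carlen, Lieb and Loss~\cite{CLL} and Gaussian isoperimetry.

Section~\ref{s:char} introduces approximate characters and states the formula, which is proved in Section~\ref{s:formula}. Section~\ref{s:struct} finds a group inside every nearly extremal hypercube. Section~\ref{s:exact} completes the proofs, and Section~\ref{s:concl} lists what remains open.

\section{Approximate characters}\label{s:char}

Throughout, $n$ is large and implicit constants depend only on $d$. We write $\E_t$ for the average over the entries of $L$, and $\E_{t\ni v}$ for the average over those containing $v$. Any $r-1\ge2$ coordinates of a random entry are independent and uniform.

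Norms and inner products on $V_i$, and on products of classes, refer to the uniform probability measure. For $u:V\to\mathbb C$, let $u_i$ be its restriction to $V_i$, let $u_{-i}=\bigotimes_{j\ne i}u_j$, and let $u(A)=\prod_{v\in A}u(v)$. We call $u$ \emph{normalized} if $\|u_i\|=1$ for all $i$. To \emph{rephase} $u$ is to multiply each $u_i$ by a number of modulus $1$. For a multilinear form $\Phi(u)=\E[F(x_1,\dots,x_j)u_1(x_1)\cdots u_j(x_j)]$ we put $\|\Phi\|=\|F\|$.

The form we study is $\Lambda(u)=\E_tu(t)$, and $\|\Lambda\|^2=n$. For a function $f$ on $V_i$, let $I_if$ be the function on $\prod_{j\ne i}V_j$ that evaluates $f$ at the point completing its argument to an entry. Then $I_i$ is an isometry and $\Lambda(u)=\ip{I_iu_i}{\bar u_{-i}}$. Hence $|\Lambda(u)|\le\prod\|u_i\|$, and for normalized $u$,
\begin{equation}\label{iso}
I_iu_i=\Lambda(u)\bar u_{-i}+R_i,\qquad\|R_i\|^2=1-|\Lambda(u)|^2.
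\end{equation}

Let $\theta=n^{-1/40}$, and let $\Omega$ be the set of normalized $u$ with $|\Lambda(u)|\ge1-\theta^2$. For $u,u'\in\Omega$, the numbers $c_i=|\ip{u_i}{u_i'}|$ satisfy $c_i=\prod_{j\ne i}c_j+O(\theta)$ by~\eqref{iso}. The largest of them therefore satisfies $c\le c^2+O(\theta)$. So either all $c_i$ are $O(\theta)$, or all are $1-O(\theta)$. The second alternative is an equivalence relation, and it splits $\Omega$ into finitely many compact \emph{clusters}.

In each cluster fix a function $\chi$ that maximizes $|\Lambda|$, rephased so that $\lambda_\chi=\Lambda(\chi)>0$. We choose the constant $1$ in its cluster. These functions are the \emph{approximate characters} of $L$, and we denote their set by $\X$. The \emph{defect} of $\chi$ is $\eta_\chi=1-\lambda_\chi\le\theta^2$.

Since $\chi$ is a local maximum of $|\Lambda|$ among normalized functions, fixing all arguments but the $i$-th to be those of $\chi$ gives the functional $f\mapsto\Lambda(\chi)\ip f{\chi_i}$. That is,
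\begin{equation}\label{crit}
\Lambda(\chi)\bar\chi(v)=\E_{t\ni v}\chi(t\setminus v)\qquad(v\in V).
\end{equation}
This identity is preserved by rephasing. By Cauchy--Schwarz it gives $|\chi(v)|\le1/\lambda_\chi$. As $|\chi_i|^2$ has mean $1$, it follows that
\begin{equation}\label{unimod}
\E_{v\in V_i}\bigl|1-|\chi(v)|^2\bigr|=O(\eta_\chi),\qquad\E_t|\chi(t)-1|^2=O(\eta_\chi).
\end{equation}

\begin{lemma}\label{bessel}
For every $i$, every $\chi\in\X$ and every $f:V_i\to\mathbb C$,
\[
\sum_{\chi'\ne\chi}|\ip{\chi_i}{\chi_i'}|^2=O(\theta^2),\qquad\sum_{\chi'\in\X}|\ip f{\chi'_i}|^2\le(1+O(\theta^2))\|f\|^2.
\]
In particular $|\X|\le(1+o(1))n$.
\end{lemma}

\begin{proof}
Let $\kappa^2$ be the maximum of the first sum over $i$ and $\chi$. By Cauchy--Schwarz, the off-diagonal entries in any row of the Gram matrix of $\{\chi'_{-i}\}$ have absolute sum at most $\kappa^2$. Thus $\sum_{\chi'}|\ip F{\bar\chi'_{-i}}|^2\le(1+\kappa^2)\|F\|^2$ for every $F$. By~\eqref{crit} we have $\lambda_{\chi'}\ip f{\chi_i'}=\ip{I_if}{\bar\chi'_{-i}}$. Take $f=\chi_i$, substitute~\eqref{iso}, and take the $\ell^2$ norm over $\chi'\neq\chi$. This gives
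\[
(1-\theta^2)\kappa\le O(\theta)\kappa+O(\theta)\sqrt{1+\kappa^2},
\]
so $\kappa=O(\theta)$. The same identity for general $f$ gives the second bound. Summing that bound over an orthonormal basis bounds $|\X|$.
\end{proof}

Define $\ell_\chi(u)=\lambda_\chi\prod_i\ip{u_i}{\chi_i}$ and $B_\chi=\Lambda-\ell_\chi$. For $J\subseteq[r]$, let $\Lambda_J$ be the form obtained from $\Lambda$ by projecting the $i$-th argument onto $\chi_i^\perp$ for $i\in J$, and onto $\mathbb C\chi_i$ for $i\notin J$. Then $\Lambda_\emptyset=\ell_\chi$, and $\Lambda_J=0$ for $|J|=1$ by~\eqref{crit}. Applying~\eqref{iso} with some $i\notin J$, we get
\begin{equation}\label{decomp}
B_\chi=\sum_{|J|\ge2}\Lambda_J,\qquad\|\Lambda_J\|\le\sqrt{2\eta_\chi}\quad\text{for }2\le|J|<r.
\end{equation}
Let $u$ be normalized, and let $\delta$ be the largest distance from a $u_i$ to $\mathbb C\chi_i$. Then
\begin{equation}\label{local}
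|\ell_\chi(u)|\le1-\delta^2/2,\qquad|B_\chi(u)|=O(\theta\delta^2+\delta^3).
\end{equation}
If $u$ lies in the cluster of $\chi$, then $\delta=o(1)$, and so
\begin{equation}\label{near}
\delta^2\le3(1-|\Lambda(u)|),\qquad\eta_\chi\le1-|\Lambda(u)|.
\end{equation}

\begin{lemma}\label{sup}
Let $D=\lceil\theta^{-3}\rceil$ and $E=\Lambda^D-\sum_{\chi}\ell_\chi^D$. If $\prod\|u_i\|\le1$, then $E(u)=O(\theta)$, and $|\ell_\chi(u)\ell_{\chi'}(u)|\le1/4$ for all $\chi\ne\chi'$.
\end{lemma}

\begin{proof}
We may assume that $u$ is normalized. Lemma~\ref{bessel} gives $|\ip{u_i}{\chi_i}\ip{u_i}{\chi'_i}|\le1/2+o(1)$, which proves the second assertion.

If $u\notin\Omega$, then $|\ell_\chi(u)|<1-\theta^2/2$ for all $\chi$ by~\eqref{local}. So each of the $O(n)$ terms of $E(u)$ has modulus at most $e^{-1/(2\theta)}$. If $u$ lies in the cluster of $\chi$, then $\delta=O(\theta)$ by~\eqref{near}, and
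\[
|\Lambda(u)^D-\ell_\chi(u)^D|\le D\cdot O(\theta\delta^2)\,e^{-(D-1)\delta^2/3}=O(\theta).
\]
Every other $\ell_{\chi'}(u)$ is $O(\theta)$, so the remaining terms are negligible.
\end{proof}

We can now state the formula. Let $W$ be a set with exactly $w\in\{0,1,2\}$ points in each class, and let $m=n-w$. Let $T(L;W)$ be the number of partitions of $V\setminus W$ into entries of $L$. Put
\[
Z_\chi(W)=\Lambda(\chi)^m\,\bar\chi(V\setminus W),
\]
a quantity unchanged by rephasing. The inequality $x\le e^{(x^2-1)/2}$ gives $|Z_\chi(W)|\le e^{rw/2}\lambda_\chi^m$.

\begin{theorem}\label{formula}
Uniformly in $L$ and $W$,
\[
T(L;W)=\frac M{n^{w(d-1)}}\biggl(\frac1n\sum_{\chi\in\X}Z_\chi(W)+o(1)\biggr).
\]
\end{theorem}

\section{Proof of Theorem~\ref{formula}}\label{s:formula}

We say that a polynomial in the variables $u(v)$ has \emph{degree $b$} if it is homogeneous of degree $b$ in the variables of each class. For $Q$ of degree $m$, let $[Q]$ be $(n^m/m!)^r$ times the coefficient of the monomial $u(V\setminus W)$. Then
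\[
[\Lambda^m]=T(L;W)\,n^m/m!^d,\qquad[\ell_\chi^m]=Z_\chi(W).
\]
It therefore suffices to prove that $[\Lambda^m]=\fS\sum_\chi Z_\chi(W)+o(n)$.

Let $g(v)$, $v\in V$, be independent circular complex Gaussians with $\E|g(v)|^2=n$. Thus $g_i$ is a standard Gaussian vector in $L^2(V_i)$. We write $(m)_b=m!/(m-b)!$.

\subsection*{The minor arcs}
The first lemma rests on a block version of the inequality of~\cite{CLL}. We include the semigroup proof, which follows~\cite{CLL,BCLM}.

\begin{lemma}\label{block}
If $Q_j$ has degree $b_j$ and $\sum b_j=m$, then
\[
\Bigl|\Bigl[\prod_jQ_j\Bigr]\Bigr|^2\le\prod_j\left(\frac{n^{b_j}}{(m)_{b_j}}\right)^r\frac{\E|Q_j(g)|^2}{b_j!^r}.
\]
\end{lemma}

\begin{proof}
Let $(A_j)$ be a uniformly random partition of $V\setminus W$ in which $A_j$ has $b_j$ points in each class. Let $F_j$ be $(n^{b_j}/b_j!)^r$ times the coefficient of $u(A_j)$ in $Q_j$. Then $[\prod Q_j]=\E\prod F_j$. Distinct monomials in $g$ are orthogonal, so $\E|F_j|^2$ is at most the $j$-th factor on the right. It remains to show that $\E\prod|F_j|\le\prod(\E|F_j|^2)^{1/2}$.

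Let $G_j$ start at $|F_j|^2$ and evolve in time by $G_j'=\sum_\tau(G_j\circ\tau-G_j)$, where $\tau$ ranges over transpositions within a class of $V\setminus W$. Then $G_j$ remains a function of $A_j$ and tends to $\E|F_j|^2$. It is positive at positive times, unless $F_j$ vanishes identically. A transposition changes at most two parts of any partition. So the AM--GM inequality gives
\[
\Bigl(\prod_j\sqrt{G_j}\Bigr)'=\prod_j\sqrt{G_j}\cdot\sum_\tau\sum_j\frac12\Bigl(\frac{G_j\circ\tau}{G_j}-1\Bigr)\ge\sum_\tau\Bigl(\prod_j\sqrt{G_j\circ\tau}-\prod_j\sqrt{G_j}\Bigr).
\]
The right side has mean zero. Hence $\E\prod\sqrt{G_j}$ is nondecreasing, as required.
\end{proof}

The next lemma transfers Lemma~\ref{sup} to Gaussian vectors. The idea is that of Borell's large deviation principle for Gaussian chaos; see~\cite{Le}.

\begin{lemma}\label{gauss}
There is a function $\rho=\rho(g)$ with $\E\rho^{2rb}\le2\,b!^r$ for all integers $b\ge3n^{3/4}$, such that for all $g$ and all $\chi\ne\chi'$,
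\[
|E(g)|=O(\theta)\rho^{rD},\qquad|\Lambda(g)|,|\ell_\chi(g)|\le(1+\theta/D)\rho^r,\qquad|\ell_\chi(g)\ell_{\chi'}(g)|\le\rho^{2r}/3.
\]
\end{lemma}

\begin{proof}
Let $\mathcal G$ be the closed set of those $g$ with the following property. Whenever the arguments of $\Lambda$ in a nonempty set $J$ are taken from $g$ and the others are unit vectors, the value has modulus at most $C\sqrt n$ if $|J|\ge2$, and at most $Cn^{1/4}$ if $|J|=1$.

We check that $\Pr(g\in\mathcal G)\ge1/2$ for a large constant $C$. For $|J|\ge2$, the form in the remaining arguments has expected squared norm $\|\Lambda\|^2=n$. For $J=\{1\}$, say, view this form as an operator $A$ from $L^2(V_2)$ to $L^2(V_3\times\dots\times V_r)$. Then $A=\sum_{x\in V_1}n^{-1/2}g(x)A_x$, where each $\sqrt nA_x$ is an isometry. Both $\sum A_x^*A_x$ and $\sum A_xA_x^*$ have operator norm at most $1$ and trace $n$. Hence
\[
\E\tr(A^*A)^2=\tr\Bigl(\sum A_x^*A_x\Bigr)^2+\tr\Bigl(\sum A_xA_x^*\Bigr)^2\le2n.
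\]
Markov's inequality now applies in both cases.

Write $g=g^0+h$, where $g^0\in\mathcal G$ minimizes $y^2=\sum\|h_i\|^2$. The Gaussian isoperimetric inequality~\cite{Le} gives $\Pr(y>x)\le e^{-x^2}$. Put $\rho=\max(n^{3/8},y/\sqrt r)$. For $b\ge3n^{3/4}$,
\[
\E\rho^{2rb}\le n^{3rb/4}+(rb)!/r^{rb}\le2\,b!^r.
\]
The function $u=h/\rho$ satisfies $\sum\|u_i\|^2\le r$, so $\prod\|u_i\|\le1$. By~\eqref{crit} and the definition of $\mathcal G$, we have $\ip{g^0_i}{\chi_i}=O(n^{1/4})$ for every $\chi$. Expanding multilinearly and using $n^{-1/8}=\theta^5$, we obtain
\[
\rho^{-r}\Lambda(g)=\Lambda(u)+O(\theta^5),\qquad\rho^{-r}\ell_\chi(g)=\ell_\chi(u)+O(\theta^5).
\]
The three bounds follow from Lemma~\ref{sup}. For the first, note that at most one $\chi$ has $|\ell_\chi(u)|>1/2$, and that the $D$-th powers of the others are negligible.
\end{proof}

\begin{lemma}\label{minor}
There are weights $\pi_s\in[0,1]$, equal to $1$ for $s\le\sqrt n$ and to $0$ for $s>2\sqrt\theta n$, such that
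\[
[\Lambda^m]=\sum_{\chi\in\X}\sum_s\pi_s\binom ms[\ell_\chi^{m-s}B_\chi^s]+o(1).
\]
\end{lemma}

\begin{proof}
Write $m=ND+j$ with $0\le j<D$, and let $N_0=\lfloor\sqrt\theta N\rfloor\sim n^{73/80}$. Expand $\Lambda^m=\Lambda^j(E+\sum_\chi\ell_\chi^D)^N$ as a sum over words of length $N$ in the letters $E$ and $\chi\in\X$.

Consider a word with $a$ letters $E$, and with $b$ letters that differ from both $E$ and the most frequent character. There are at most $2n\binom Na(2nN)^b$ such words. By greedily pairing distinct characters we obtain at least $b/2$ disjoint pairs. Group the factors into blocks of degree between $3n^{3/4}$ and $7n^{3/4}$, without splitting a pair. There are at most $n^{1/4}$ blocks, and $n^{b_i}/(m)_{b_i}=e^{O(\sqrt n)}$ for each block degree $b_i$. By Lemmas~\ref{block} and~\ref{gauss}, the word contributes at most
\[
e^{O(n^{3/4}+\theta N)}(C\theta)^a3^{-Db/2}
\]
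in absolute value, where $C$ is a constant. Inserting the factor $e^{a+b-N_0}$, we see that the words with $a+b>N_0$ contribute at most
\[
e^{-N_0+O(n^{3/4}+\theta N)}(1+eC\theta)^N\sum_{b\ge0}\bigl(2enN3^{-D/2}\bigr)^b=o(1).
\]

In each remaining word, a unique $\chi$ occurs at least $N-N_0$ times. The words belonging to $\chi$ sum to
\[
\Lambda^j\sum_{a\le N_0}\binom Na\ell_\chi^{D(N-a)}(\Lambda^D-\ell_\chi^D)^a.
\]
Now substitute $\Lambda=\ell_\chi+B_\chi$. We get the stated sum, where $\pi_s$ is the proportion of $s$-subsets of $[m]$ that meet at most $N_0$ of $N$ fixed disjoint $D$-sets.
\end{proof}

\subsection*{The major arcs}
We need one moment estimate. The spanning tree count in its proof appears in~\cite[Section~3]{EMM3}.

\begin{lemma}\label{moment}
For every positive integer $p$, we have $\E|\Lambda(g)|^{2p}\le\bigl(2e(np+p^r)\bigr)^p$.
\end{lemma}

\begin{proof}
Wick's formula expresses the moment as a sum over $r$-tuples of perfect matchings between two $p$-sets. Each such $r$-tuple is an edge-coloured bipartite multigraph. Its term is $n^{2p-rp}$ times the number of ways to assign a point of $V_i$ to every edge of colour $i$ so that each vertex sees an entry of $L$.

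Suppose that the multigraph has $c$ components. The points on the $rp-2p+c$ edges outside a spanning forest determine all the others, as one sees by stripping leaves. So the term is at most $n^c$. This is exactly the corresponding term for $\sum_{j=1}^n\prod_{i=1}^rg_{ij}$, where the $g_{ij}$ are independent standard complex Gaussians. Hence
\[
\E|\Lambda(g)|^{2p}\le p!^2\sum_{p_1+\dots+p_n=p}\ \prod_jp_j!^{\,r-2}.
\]
At most $2^pn^q/q!\le(2e)^p(n/p)^q$ terms have exactly $q$ nonzero $p_j$, and each of them is at most $p^{(r-2)(p-q)}$. Summing over $q$ proves the lemma.
\end{proof}

We also use a standard comparison. Let $\zeta(v)$ be independent variables of mean zero, bounded by a constant, and let $\Phi$ be a multilinear form in $j$ of the classes. Then for $s\ge1$,
\begin{equation}\label{chaos}
\|\Phi(\zeta)\|_{L^s}=O\bigl(n^{-j/2}\|\Phi(g)\|_{L^s}\bigr)=O\bigl((s/n)^{j/2}\|\Phi\|\bigr).
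\end{equation}
The first bound follows by replacing one class at a time, using Khintchine's inequality. The second is Gaussian hypercontractivity.

Theorem~\ref{formula} follows from Lemma~\ref{minor}, the bound $|\X|=O(n)$, and the next lemma.

\begin{lemma}\label{major}
Let $a_s=\binom ms[\ell_\chi^{m-s}B_\chi^s]$. Then $\sum_s\pi_sa_s=\fS Z_\chi(W)+o(1)$, uniformly in $\chi$.
\end{lemma}

\begin{proof}
We drop the subscript $\chi$, and write $B(u)=\sum_tB_tu(t)$ as a sum over all tuples. Extracting the coefficient gives
\[
a_s=\lambda^{m-s}\Bigl(\frac{n^s}{(m)_s}\Bigr)^{d}\frac{n^s}{s!}\sum_{t_1,\dots,t_s}B_{t_1}\cdots B_{t_s}\,\bar\chi\bigl(V\setminus(W\cup t_1\cup\dots\cup t_s)\bigr),
\]
where the tuples $t_j$ are disjoint from each other and from $W$.

We turn this sum into a moment. For $v\notin W$, let $z(v)=\bar\chi(v)$ if $|\chi(v)|\ge1/2$. Otherwise let $z(v)$ be a random number of modulus $1/2$ with mean $\bar\chi(v)$. Let $\xi(v)=2e^{i\alpha_v}/z(v)$, where the angle $\alpha_v$ has density $(1+\cos\alpha)/2\pi$. All these choices are independent. Put $\xi=0$ on $W$.

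Given $z$, the variable $\xi(v)$ has mean $y(v)=1/z(v)$ for $v\notin W$, and $\E\xi(v)^j=0$ for all $j\ge2$. Therefore, with $Y=nB(\xi)$ and $P=z(V\setminus W)$,
\begin{equation}\label{as}
a_s=\lambda^{m-s}\Bigl(\frac{n^s}{(m)_s}\Bigr)^{d}\frac{\E[PY^s]}{s!}.
\end{equation}
Here $\E P=\bar\chi(V\setminus W)$. Also $|P|\le e^r$, because $|z(v)|\le e^{(|\chi(v)|^2-1)/2}$.

Condition on $z$, put $y=0$ on $W$, and write $\xi=y+\zeta$. Let $\tau=\sqrt{\eta+1/n}$. For $v\notin W$ we have $|y(v)-\chi(v)|=O(|1-|\chi(v)|^2|)$, so~\eqref{unimod} gives $\|y_i-\chi_i\|=O(\tau)$.

Let $K\subset[r]$ have size $j<r$, and substitute $y_i$ into $B$ for all $i\notin K$. The resulting $j$-linear form has norm $O(\tau^{\max(3-j,1)})$. Indeed, in~\eqref{decomp} a term with $J\neq[r]$ contributes $O(\tau^{1+|J\setminus K|})$. The term $J=[r]$ contributes $O(\tau^{r-j})$, since the maps $I_i$ are isometries. Now~\eqref{chaos}, Lemma~\ref{moment} and the inequality $\tau^2\sqrt{ns}\le n\tau^3+\tau s$ give, for $1\le s\le n$,
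\begin{equation}\label{Y}
\begin{aligned}
\|Y-n\Lambda(\zeta)\|_{L^s}&=O\bigl(n\tau^3+\tau s+s\sqrt{s/n}\bigr),\\
\|n\Lambda(\zeta)\|_{L^s}&=O\bigl(n^{(3-r)/2}\sqrt s+s\sqrt{s/n}\bigr).
\end{aligned}
\end{equation}
Thus, for $1\le s\le2\sqrt\theta n$ and a constant $C$,
\begin{equation}\label{dom}
|a_s|\le\lambda^m\frac{C^s}{s!}\Bigl((n\tau^3)^s+s^{s/2}+(\theta^{1/4}s)^s\Bigr).
\end{equation}
Since $n\tau^3=O(\theta(n\eta+1))$, it follows that $\sum\pi_s|a_s|=O(e^{-n\eta/2})$. This proves the lemma when $n\eta\ge\log n$, for then $Z_\chi(W)=o(1)$ as well.

Assume that $n\eta<\log n$, so that $n\tau^3=o(1)$. By~\eqref{dom} it is enough to estimate $a_s$ for each fixed $s$. If $r\ge4$, then~\eqref{Y} gives $a_s=o(1)$ for $s\ge1$, while $a_0=Z_\chi(W)$.

If $r=3$, then up to $o(1)$ the conditional moment $\E Y^s$ equals
\[
n^{-s}\sum_{t_1,\dots,t_s\in L}\E\,\zeta(t_1)\cdots\zeta(t_s).
\]
A term vanishes unless every point that is covered is covered at least twice. A connected family of $q$ entries with this property has at most $3q/2$ points. List it so that each entry after the first meets an earlier one. The first entry has $n^2$ choices. A later one has $O_s(n)$ choices if it brings two new points, which happens at most $(3q/2-3)/2$ times, and $O_s(1)$ choices otherwise. So there are $O_s(n^{3q/4+1/2})$ such families, and this is $o(n^q)$ for $q\ge3$.

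The main terms are therefore those consisting of disjoint entries, each taken twice. We have $\E\zeta(t)^2=-y(t)^2$, and $\E_ty(t)^2=1+o(1)$ by~\eqref{unimod}. Hence $\E Y^s$ tends to $(-1)^{s/2}(s-1)!!$ for even $s$, and to $0$ for odd $s$, uniformly in $z$. Substituting in~\eqref{as} and using $\sum_j(-1/2)^j/j!=e^{-1/2}$ completes the proof.
\end{proof}

\section{Nearly extremal hypercubes}\label{s:struct}

For a map $\phi$ from $V$ to an abelian group, we write $\phi(A)=\sum_{v\in A}\phi(v)$.

\begin{proposition}\label{rough}
Consider a sequence of hypercubes with $n\to\infty$, with $k$ constant, and with $T(L)\ge(1-o(1))M/k$. Along a subsequence, $T(L)=(1+o(1))M/k$, and there are an abelian group $G$ of order $n/k$ and a map $\psi:V\to G$ such that:
\begin{enumerate}
\item[(a)] $\psi$ is $k$-to-one on each class, and $\psi(V)=0$;
\item[(b)] only $o(n^{d-1})$ entries $t$ have $\psi(t)\ne0$;
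\item[(c)] $T(L;t)=(1+o(1))M/(kn^{d-1})$, uniformly over all tuples $t$ with $\psi(t)=0$.
\end{enumerate}
\end{proposition}

The rest of this section proves the proposition. We pass to subsequences freely.

\subsection*{Finding a group}
Let $\omega=\log\log n$ and $\eta=\omega/n$. Let $\X_0$ be the set of approximate characters of defect at most $\eta$. All others have $Z_\chi(W)=o(1)$. Since $|Z_\chi(\emptyset)|\le1$, Theorem~\ref{formula} gives $|\X_0|\ge n/3$. We write $u\sim u'$ if, after rephasing, $\|u_i-u_i'\|^2=O(\eta)$ for all $i$.

\begin{lemma}\label{group}
There are a finite abelian group $H$, a map $\phi:V\to H$, and an injection $\gamma\mapsto\chi_\gamma$ from $\widehat H$ to $\X$ whose image contains $\X_0$, such that $\chi_\gamma\sim\gamma\circ\phi$ for all $\gamma$ and $\Pr_t(\phi(t)\ne0)=O(\eta)$.
\end{lemma}

\begin{proof}
Write $\chi=|\chi|\chi^\circ$ with $|\chi^\circ|=1$. If $\chi$ has defect $O(\eta)$, then~\eqref{unimod} gives $\chi^\circ\sim\chi$ and $\E_t|\chi^\circ(t)-1|^2=O(\eta)$. A \emph{product of length $j$} is a pointwise product of $j$ functions $\chi^\circ$ or $\overline{\chi^\circ}$ with $\chi\in\X_0$. A product $u$ of bounded length has $|\Lambda(u)|=1-O(\eta)$. So it lies in a cluster, and by~\eqref{near} the representative $\chi$ of that cluster has defect $O(\eta)$ and satisfies $\chi\sim u$.

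The numbers $|\ip{u_i}{u_i'}|$ do not change if $u$ and $u'$ are both conjugated, or both multiplied by one function of modulus $1$. So, among products of bounded length, lying in the same cluster is compatible with multiplication and conjugation. Let $\Gamma_j$ be the set of clusters containing a product of length $j$. These sets increase with $j$, as $1\in\X_0$.

Suppose that $\Gamma_9\ne\Gamma_8$. Then there are clusters $a_j\in\Gamma_j\setminus\Gamma_{j-1}$ for $j=0,3,6,9$, where $\Gamma_{-1}=\emptyset$. The four sets $a_j\Gamma_1$ are disjoint, and each has at least $n/3$ elements. This contradicts Lemma~\ref{bessel}. So $\Gamma_9=\Gamma_8$, and $\Gamma_8$ is an abelian group. Identify it with $\widehat H$, where $H$ is its dual. Let $\chi_\gamma$ be the representative of the cluster $\gamma$, and let $u_\gamma=\chi_\gamma^\circ$. Then $u_\gamma u_{\gamma'}\sim u_{\gamma\gamma'}$.

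Given an entry $(o_1,\dots,o_r)$, put $F_v(\gamma)=u_\gamma(v)\overline{u_\gamma(o_i)}$ for $v\in V_i$. By averaging, we can choose the entry so that
\[
\E_{v,\gamma,\gamma'}|F_v(\gamma)F_v(\gamma')-F_v(\gamma\gamma')|^2=O(\eta),\qquad\E_{t,\gamma}\Bigl|\prod_{v\in t}F_v(\gamma)-1\Bigr|^2=O(\eta).
\]
We now use the Fourier analysis of the linearity test~\cite{BCHKS}. We have
\[
\E_{\gamma,\gamma'}F_v(\gamma)F_v(\gamma')\overline{F_v(\gamma\gamma')}=\sum_{h\in H}|\widehat F_v(h)|^2\widehat F_v(h),\qquad\sum_{h\in H}|\widehat F_v(h)|^2=1.
\]
Choosing $\phi(v)$ to maximize $\re\widehat F_v$ therefore gives $\E_{v,\gamma}|F_v(\gamma)-\gamma(\phi(v))|^2=O(\eta)$. It follows that
\[
2\Pr_t(\phi(t)\ne0)=\E_{t,\gamma}|\gamma(\phi(t))-1|^2=O(\eta).
\]
By Markov's inequality, $u_\gamma\sim\gamma\circ\phi$ for more than half of all $\gamma$. Every $\gamma$ is a product of two of these, so the same holds for all $\gamma$.
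\end{proof}

Let $\mu_v$ be the distribution of $-\phi(t\setminus v)$ for a random entry $t\ni v$, and let $\beta_v=1-\mu_v(\phi(v))$. Then $\sum_v\beta_v=O(\omega)$, so only $O(\omega)$ points have $\beta_v\ge1/2$. Give each of these points a label that maximizes $\mu_v$. This preserves the conclusions of Lemma~\ref{group}, and changes each $\mu_v$ by $O(\eta)$. We may therefore assume that
\begin{equation}\label{mode}
\mu_v(\phi(v))\ge\max_h\mu_v(h)-O(\eta)\qquad(v\in V).
\end{equation}

\subsection*{A sum of independent variables}
Let $U=\{v:\beta_v\ge1/\log n\}$, so that $|U|=O(\omega\log n)$. We define independent $H$-valued random variables $X_j$, indexed by the disjoint union of $U$ and $[n]$.
\begin{itemize}
\item For $v\in U$, let $X_v=\phi(t)$ for a random entry $t\ni v$.
\item For $j\in[n]$, take a random entry $t$. Let $X_j=\phi(t)$ if $t$ misses $U$, and $X_j=0$ otherwise.
\end{itemize}
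Let $S$ be the sum of all the variables, and let $S_W$ be the sum with those indexed by $U\cap W$ omitted. Define a measure on $H\setminus\{0\}$ by $\nu(h)=\sum_j\Pr(X_j=h)$. A random entry meets $U$ twice with probability $O(|U|^2/n^2)$, so
\begin{equation}\label{nu}
\sum_{h\ne0}\bigl|\nu(h)-n\Pr_t(\phi(t)=h)\bigr|=o(1).
\end{equation}

\begin{lemma}\label{prob}
Uniformly in $W$,
\[
T(L;W)=\frac M{n^{w(d-1)}}\Bigl(\frac{|H|}n\Pr\bigl(S_W=\phi(V\setminus W)\bigr)+o(1)\Bigr).
\]
Moreover, $\E_{v\in V_i}\gamma(\phi(v))=O(\eta)$ for all $i$ and all $\gamma\ne1$.
\end{lemma}

\begin{proof}
Fix $\gamma$, and put $p=\E_t\gamma(\phi(t))$ and $p_v=\E_{t\ni v}\gamma(\phi(t))$. Rephase $\chi=\chi_\gamma$ to be as close as possible to $\gamma\circ\phi$, and write $\chi(v)=\gamma(\phi(v))(1+\delta_v)$. The $\delta_v$ are bounded, and on each class they have real mean and mean square $O(\eta)$. Since $\chi$ is normalized, their mean is $O(\eta)$ too. Expanding products and using Cauchy--Schwarz, we get $\Lambda(\chi)=1+O(\eta)$, and then from~\eqref{crit},
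\[
\bar\delta_v=p_v-1+O(\sqrt{\beta_v\eta}+\eta)=O(\beta_v+\eta).
\]
In particular $\sum|\delta_v|=O(\omega)$. Any two coordinates of a random entry are independent, so
\[
\Lambda(\chi)=p+\frac1n\sum_v\delta_vp_v+O(\eta^2).
\]
For $v\notin U$, both $\delta_v$ and $p_v-1$ are $O(1/\log n)$. For $v\in U$ we have $1+\bar\delta_v=p_v+O(\sqrt\eta)$. Therefore
\begin{align*}
m\log\Lambda(\chi)&=n(p-1)+\sum_{v\notin U}\delta_v+\sum_{v\in U}(|p_v|^2-p_v)+o(1),\\
\sum_{v\notin U\cup W}\log(1+\bar\delta_v)&=\sum_{v\notin U}\bar\delta_v+o(1),\\
\sum_{v\notin U}(\delta_v+\bar\delta_v)&=\sum_{v\in U}(1-|p_v|^2)+o(1).
\end{align*}
The last line uses $\sum_v(|1+\delta_v|^2-1)=0$. So the first two lines add up to
\[
n(p-1)-\sum_{v\in U}(p_v-1)+o(1)=n\bigl(\E\gamma(X_1)-1\bigr)+o(1).
\]
Consequently
\[
Z_\chi(W)=\overline{\gamma(\phi(V\setminus W))}\,\bigl(\E\gamma(X_1)\bigr)^n\prod_{v\in U\setminus W}p_v+o(1)=\E\gamma\bigl(S_W-\phi(V\setminus W)\bigr)+o(1).
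\]
Summing over $\gamma$ in Theorem~\ref{formula} proves the first assertion.

If $\gamma\ne1$, then $\chi$ is not in the cluster of $1$, so the means $e_i=\E\chi_i$ are $O(\theta)$. Averaging~\eqref{crit} over $V_i$ gives $\Lambda(\chi)\bar e_i=\prod_{j\ne i}e_j$, which forces all $e_i$ to vanish. The second assertion now follows from $\sum|\delta_v|=O(\omega)$.
\end{proof}

Let $f_i(h)$ be the number of points of $V_i$ with label $h$. Lemma~\ref{prob} and Parseval's identity give $\sum_h(f_i(h)-n/|H|)^2=O(\omega^2)$. Since $n/3\le|H|\le(1+o(1))n$, we have $n/|H|=q+o(1)$ for a positive integer $q$. Also $f_i(h)=q$ outside a set $A_i$ of $O(\omega^2)$ labels. Fourier inversion and the independence of any $r-1$ coordinates give, uniformly in $h$,
\begin{equation}\label{ds}
\sum_{v\in V_i}\mu_v(h)=\frac n{|H|}\sum_\gamma\gamma(h)\prod_{j\ne i}\E_{v\in V_j}\gamma(\phi(v))=q+o(1).
\end{equation}

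By Lemma~\ref{prob} and our assumption on $T(L)$,
\[
\Pr(S=\phi(V))\ge q/k-o(1).
\]
In particular $q\le k$. Adding an independent variable cannot increase the largest atom of a distribution. So every sum of some of the $X_j$ has an atom of size at least $1/2-o(1)$. By~\eqref{mode}, it follows that $\Pr(X_j=0)\ge1/2-o(1)$ for all $j$.

\begin{claim}\label{atom}
If $S$ has an atom of size $1-o(1)$, then $\nu$ has total mass $o(1)$. The same holds for any subfamily of the variables and in any quotient of $H$. Furthermore, $\nu(\{h:2h\ne0\})=O(1)$.
\end{claim}

\begin{proof}
As $\Pr(X_j=0)\ge1/3$, we have
\[
|\E\gamma(X_j)|^2\le1-\frac23\sum_h\Pr(X_j=h)(1-\re\gamma(h)).
\]
By Fourier inversion and Jensen's inequality, for any nonempty $A\subseteq H\setminus\{0\}$, every atom of $S$ has size at most
\[
\max_{h\in A}\E_\gamma\exp\Bigl(-\tfrac13\nu(A)(1-\re\gamma(h))\Bigr).
\]
If $h$ has order $a\ge2$, then $\gamma(h)$ is a uniformly random $a$-th root of unity. So the average is bounded away from $1$ when $\nu(A)$ is bounded away from $0$. It is also at most $1/a+O(\nu(A)^{-1/2})$. The last assertion follows because $S$ has an atom of size at least $1/2-o(1)$, and $1/a\le1/3$ when $2h\ne0$.
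\end{proof}

Suppose first that $q=k$. Then $\nu$ has mass $o(1)$, so $\sum\beta_v=o(1)$ by~\eqref{nu}. Now~\eqref{ds} shows that $f_i(h)=k$ for all $i$ and $h$. Each $S_W$ is zero with probability $1-o(1)$, and hence $\phi(V)=0$. Proposition~\ref{rough} follows from Lemma~\ref{prob}, with $G=H$ and $\psi=\phi$.

\subsection*{The remaining case}
From now on $q=1$ and $k=2$, so $r$ is odd and $n\equiv2\pmod4$.

\begin{claim}\label{order}
$|H|=n$.
\end{claim}

\begin{proof}
Call $h\ne0$ \emph{popular} if $\nu(h)\ge\log^{-3}n$, and \emph{rare} otherwise. There are $O(\omega\log^3n)$ popular values. The probability that $S=\phi(V)$ and some $X_j$ is rare is at most
\[
\sum_j\max_{h\text{ rare}}\Pr(X_j=h)\le(|U|+1)\log^{-3}n=o(1).
\]
The probability that no $X_j$ is rare is at most $e^{-\nu(\mathrm{rare})}$. Hence $\nu(\mathrm{rare})\le\log2+o(1)<0.7$.

Let $\Sigma$ be the set of signed sums of at most $\omega^2$ popular values, including $0$. Then $|\Sigma|=n^{o(1)}$. Choose $x_i\in V_i$ at random for $i\ge3$, put $c=\sum_{i\ge3}\phi(x_i)$, and consider the $n$ entries containing these points. The variable $c$ takes each value with probability $O(\eta)$. By~\eqref{nu} and Markov's inequality, we can fix the $x_i$ so that none of these entries has a rare sum, at most $\omega^2$ have a nonzero sum, and $c+A_1+A_2$ misses $\Sigma$.

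For each of the $n$ entries $t=\{x_1,\dots,x_r\}$, draw an arc in $H$ from $\phi(x_1)$ to $-c-\phi(x_2)=\phi(x_1)-\phi(t)$. A vertex $h$ has out-degree $f_1(h)$ and in-degree $f_2(-c-h)$. Two vertices in one weak component differ by an element of $\Sigma$. Let $A$ be the union of the weak components that meet $A_1$. By the choice of $c$, every vertex of $A$ has in-degree $1$. So $\sum_{h\in A}f_1(h)=|A|$. Outside $A$ we have $f_1=1$, and therefore $n=\sum_hf_1(h)=|H|$.
\end{proof}

Thus $H$ has a unique element $\sigma$ of order $2$, and $\sigma$ is the sum of all its elements. Let $\sgn$ be the character of order $2$. Call $h$ \emph{odd} if $\sgn(h)=-1$, and \emph{even} otherwise. Then $\sigma$ is odd.

\begin{claim}\label{parity}
$S\in\{0,\sigma\}+h$ with probability $1-o(1)$ for some $h$, and $\E\sgn(S)=o(1)$.
\end{claim}

\begin{proof}
Suppose first that two points $v,v'\in V_i$ have the same label $h_0$. By~\eqref{ds} and~\eqref{mode}, both lie in $U$, and the largest atoms of $X_v$ and $X_{v'}$ have size $1/2+o(1)$. Their sum has an atom of size at least $1/2-o(1)$, say at $s$. So with probability $1-o(1)$, the value $s-X_v$ is one of the at most two atoms of $X_{v'}$ of size at least $0.4$. Hence, up to $o(1)$ in total variation, $X_v$ is uniform on $\{0,h\}$ for some $h\neq0$, and $X_{v'}$ is uniform on $\{0,h\}$ or on $\{0,-h\}$.

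If $h=\sigma$, then $\E\sgn(X_v)=o(1)$ and
\[
\Pr(S\in\{0,\sigma\}+\phi(V))=2\Pr(S=\phi(V))+o(1)=1-o(1),
\]
as required.

If $h\neq\sigma$, then $X_v+X_{v'}$ has atoms of sizes about $1/4,1/2,1/4$. So the sum of the other variables has an atom of size $1-o(1)$, and by Claim~\ref{atom} they all vanish with probability $1-o(1)$. Thus only $o(n^{d-1})$ entries avoid $v,v'$ and have a nonzero sum. For $j\ne i$ it follows that $\beta_x=o(1)$ on $V_j$, so $\phi$ is bijective on $V_j$ by~\eqref{ds}. On $V_i\setminus\{v,v'\}$ the $\beta_x$ sum to $o(1)$. So~\eqref{ds} forces $X_{v'}$ to be nearly uniform on $\{0,h\}$, with $f_i(h_0)=2$, $f_i(h_0-h)=0$, and $f_i=1$ elsewhere. Then $\phi(V)=r\sigma+h=\sigma+h$. But the only atom of $S$ of size more than $1/3$ is at $h$, a contradiction.

Suppose now that $\phi$ is bijective on every class. Then $\phi(V)=\sigma$, so $\Pr(S=\sigma)\ge1/2-o(1)$. Since $\E\sgn(X_j)\ge-o(1)$ for all $j$, any sum of some of the variables is odd with probability at most $1/2+o(1)$. Hence $\E\sgn(S)=o(1)$, and $S$ takes an odd value other than $\sigma$ with probability $o(1)$.

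By Claim~\ref{atom}, the event that all $X_j$ lie in $\{0,\sigma\}$ has probability bounded away from zero. The parity bound above also holds conditionally on this event. So every sum of some of the variables equals $0$ with probability bounded away from zero.

Split the variables into two families, with sums $S'$ and $S''$. By the last two paragraphs, each of $S'$ and $S''$ takes an odd value other than $\sigma$ with probability $o(1)$. If $S''$ is odd with probability bounded away from zero, then $S'$ also takes a nonzero even value with probability $o(1)$. In that case $S'\in\{0,\sigma\}$ with probability $1-o(1)$.

If some splitting makes both $S'$ and $S''$ odd with probability bounded away from zero, we are done. Otherwise, along a subsequence, a single variable $X_j$ accounts for all but $o(1)$ of $\sum_i\Pr(X_i\text{ odd})$. Take $S''=X_j$. It is odd with probability $1/2-o(1)$ and zero with probability $1/2-o(1)$. So again both $S'$ and $S''$ lie in $\{0,\sigma\}$ with probability $1-o(1)$.
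\end{proof}

Let $G=H/\{0,\sigma\}$, and let $\psi$ be induced by $\phi$. Claims~\ref{atom} and~\ref{parity} show that $\nu(H\setminus\{0,\sigma\})=o(1)$. With~\eqref{nu}, this gives (b). Summing~\eqref{ds} over a coset of $\{0,\sigma\}$ shows that $\psi$ is two-to-one on each class. Since $G$ has odd order, $\psi(V)=0$, which gives (a). The variable $S$ is uniform on $\{0,\sigma\}$ up to $o(1)$, so $T(L)=(1/2+o(1))M$ by Lemma~\ref{prob}.

For (c), it suffices by the same lemma to show that $\E\sgn(S_t)=o(1)$ for every tuple $t$. Let $p_v=\E_{t'\ni v}\sgn(\phi(t'))$, and let $v'$ be the other point in the class of $v$ with $\psi(v')=\psi(v)$. By (b) and~\eqref{ds}, the measure $\mu_v+\mu_{v'}$ gives mass $1+o(1)$ to each of the two labels over $\psi(v)$. Thus $|p_v|=|p_{v'}|+o(1)$. For $v\in t$, either $p_{v'}$ is a factor of $\E\sgn(S_t)$, or $v'\notin U$ and $p_{v'}=1-o(1)$. Therefore
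\[
|\E\sgn(S_t)|^2\le|\E\sgn(S_t)|\prod_{v\in t}|p_v|+o(1)\le|\E\sgn(S)|+o(1)=o(1).
\]
This completes the proof of Proposition~\ref{rough}.\qed

\section{Proofs of Theorems~\ref{main} and~\ref{stab}}\label{s:exact}

We begin with the lower bound. For $k=1$ it is already in~\cite{EMM1,Eb}.

\begin{lemma}\label{lower}
$T(d,n)\ge(1-o(1))M/k$.
\end{lemma}

\begin{proof}
Choose an abelian group $G$ of order $n/k$ with $r\sum_{x\in G}x=0$. The cyclic group works if $r$ is even or $n/k$ is odd. Otherwise $4\mid n$, and $\Z_2\times\Z_{n/2}$ works. Let $L$ be a standard hypercube over $G$, with labelling $\psi$. By~\eqref{near}, the functions $\gamma\circ\psi$ with $\gamma\in\widehat G$ are, up to rephasing, $n/k$ distinct members of $\X$. Each has $Z_\chi(\emptyset)=1$. If $k=1$, then $\X$ has only $o(n)$ other members, and Theorem~\ref{formula} applies.

If $k=2$, give the two points with each label in each class opposite signs. The two fillings of a subcube consist of its tuples with sign product $+1$, and of those with sign product $-1$. Choose the fillings independently at random.

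Suppose that $\X$ has a further member $\chi$. By Lemma~\ref{bessel}, $\chi_i$ is within $O(\theta)$ in norm of a function $v\mapsto\operatorname{sign}(v)F_i(\psi(v))$ with $|F_i|\le2$. Then $\Lambda(\chi)$ is within $o(1)$ of the average of $\pm\prod F_i(h_i)$ over the $(n/2)^d$ subcubes $(h_1,\dots,h_r)$, where the signs are independent and uniform. For fixed $F_1,\dots,F_r$, Hoeffding's inequality shows that this average exceeds $1/2$ in modulus with probability at most $e^{-cn^d}$, for a constant $c>0$. A union bound over a net of $e^{O(n)}$ choices shows that, with high probability, no such $\chi$ exists. Theorem~\ref{formula} then gives $T(L)=(1/2+o(1))M$.
\end{proof}

By Lemma~\ref{lower}, Proposition~\ref{rough} applies to every sequence of extremal hypercubes with $k$ constant. Hence $T(d,n)=(1+o(1))M/k$. It remains to prove Theorem~\ref{stab}.

\begin{proof}[Proof of Theorem~\ref{stab}]
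If the theorem fails, there is a sequence of counterexamples $L$ with $n\to\infty$, $\varepsilon\to0$ and $k$ constant. Take $G$ and $\psi$ from Proposition~\ref{rough}. Call an entry $t$ \emph{bad} if $\psi(t)\ne0$, and let $K=o(n^{d-1})$ be the number of bad entries.

The tuples with $\psi(t)=0$ fall into $(n/k)^d$ \emph{boxes}, each a product of $r$ fibres of $\psi$. A box contains at most $k^d$ entries of $L$. If it contains exactly $k^d$, they form a Latin hypercube of order $k$, and we call the box \emph{full}. Since $|L|=n^d$, at most $K$ boxes are not full.

Let $L_0$ be the set of entries in full boxes. Extend $L_0$ to a standard hypercube $L'$ by filling every other box with a hypercube of order $k$. If $A$ is the number of entries of $L$ in boxes that are not full, then
\[
|L\setminus L_0|=|L'\setminus L_0|=A+K\le2^dK.
\]

Put $T_1=M/(kn^{d-1})$, and let $T_0$ be the number of transversals contained in $L_0$. By Theorem~\ref{formula}, $T(L;t\cup t')=O(T_1/n^{d-1})$ for all disjoint tuples $t,t'$. Since $\psi(V)=0$, no transversal has exactly one bad entry. So a transversal of $L$ that is not contained in $L_0$ uses one of the $A$ entries above, or uses two bad entries. By Proposition~\ref{rough}(c),
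\[
T(L)\le T_0+(1+o(1))AT_1+O(K^2T_1/n^{d-1})=T_0+AT_1+o(KT_1).
\]
On the other hand, let $t\in L'\setminus L_0$. The number of transversals of $L'$ consisting of $t$ and $n-1$ entries of $L_0$ is at least
\[
T(L;t)-\sum_{t'\in L\setminus L_0,\ t'\cap t=\emptyset}T(L;t\cup t')=(1-o(1))T_1.
\]
Thus $T(L')\ge T_0+(A+K)T_1-o(KT_1)$. Combining the two estimates,
\[
\varepsilon T(d,n)\ge T(L')-T(L)\ge(1-o(1))KT_1=(1-o(1))K\,T(d,n)/n^{d-1}.
\]
Hence $K\le2\varepsilon n^{d-1}$ and $|L\setminus L'|\le2^{d+1}\varepsilon n^{d-1}$, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
By Theorem~\ref{main} we need only compare abelian groups, and an abelian group of squarefree order is cyclic. Among groups of large order $2^a$, the group $\Z_2^a$ has strictly the most transversals~\cite[Corollary~1.5]{EMM2}.

An abelian group whose elements have a nonzero sum has no transversals. By~\cite[Theorem~1.4]{EMM2}, any other abelian group of order $n$ has
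\[
e^{-1/2}\Bigl(1+\frac1{3n}+\frac i{4n^2}+O(n^{-2})\Bigr)\frac{n!^2}{n^{n-1}}
\]
transversals, where $i$ is the number of solutions of $2x=0$. We have $i\le2^a$, with equality for $\Z_2^a\times\Z_b$, whose elements sum to zero when $a\ne1$.
\end{proof}

\section{Concluding remarks and open questions}\label{s:concl}

Theorem~\ref{main} needs a lower bound on $n$. For $n=8$, the two nonabelian groups share the maximum $T(8)=384$ with the noncyclic abelian ones~\cite{MMW,Wa}. Our proof gives no reasonable value of $n_0$, and we do not know whether $n_0$ can be taken independent of $d$.

We have not decided, in general, which standard hypercubes are best. For $k=1$, all abelian groups that have transversals give the same count to first order. Wanless~\cite{Wa} asks whether a direct sum of cyclic groups of prime order always has the most transversals among groups. By Theorem~\ref{main}, a positive answer would identify an extremal Latin square of every large order $n\not\equiv2\pmod4$.

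For $k=2$, Lemma~\ref{lower} shows that a random choice of turned subcubes is asymptotically optimal, so the exact maximum depends on terms of lower order.

\begin{question}
For large $n\equiv2\pmod4$, which abelian group of order $n/2$, and which choice of turned subsquares, give a Latin square with $T(n)$ transversals?
\end{question}

\end{document}
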